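\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}

\title{The Pearcey-$\beta$ process:\\ where two Tracy-Widom-$\beta$ edges meet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a gap in Dyson Brownian motion closes, two Tracy-Widom-$\beta$ edges collide. We prove that for every $\beta>0$ the particles near the collision have a universal scaling limit, the Pearcey-$\beta$ process. The initial condition is arbitrary: convergence holds if and only if
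$$\max_i\,(\lambda_i(0)-w)^{-4}\Big/\sum_i(\lambda_i(0)-w)^{-4}\longrightarrow 0,$$
where $w$ is the critical point of the gap.
\end{abstract}

\section{Introduction}

Fix $\beta>0$ and let $\lambda_1(t)\le\dots\le\lambda_n(t)$ follow Dyson Brownian motion,
\begin{equation}\label{DBM}
d\lambda_i=\sqrt{2/\beta}\,dB_i+\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j}.
\end{equation}
By C\'epa and L\'epingle (1997), this equation has a unique strong solution for every $\beta>0$ and every ordered initial condition, ties allowed, and each term of the drift is almost surely locally integrable in time. For $\beta=1,2,4$ it describes the eigenvalues of a fixed matrix plus a matrix Brownian motion.

If all particles start at $0$, their law at time $1$ is the $\beta$-ensemble, with density proportional to $e^{-\beta\sum\lambda_k^2/4}\prod_{j<k}|\lambda_j-\lambda_k|^\beta$. Using the tridiagonal model of Dumitriu and Edelman (2002), Ram\'irez, Rider and Vir\'ag (2011) proved that in this case
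\begin{equation}\label{RRV}
\Big(n^{1/6}\big(2\sqrt n+\lambda_k(1)\big)\Big)_{k\ge1}\Longrightarrow(\Lambda_{k-1})_{k\ge 1}
\end{equation}
in the sense of finite-dimensional distributions. Here $\Lambda_0<\Lambda_1<\cdots$ are the eigenvalues of the stochastic Airy operator $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}B'_x$, and $TW_\beta=-\Lambda_0$. Dumaz and Vir\'ag (2013) showed that
$$\PP(TW_\beta>a)=a^{-3\beta/4+o(1)}\exp\big(-\tfrac23\beta a^{3/2}\big),$$
so an edge particle rarely strays far into the empty region next to it. We ask what happens when that empty region disappears.

For a general initial condition, the density of \eqref{DBM} is a free convolution with a semicircle law (Biane 1997). It has three generic local shapes: the bulk, the square-root edge, and the cubic-root cusp that forms when two edges meet. The first two are well understood for all $\beta$. The bulk limit was constructed by Valk\'o and Vir\'ag (2009). The dynamical version of \eqref{RRV} was constructed by Landon (2020) for $\beta\geq 1$, and by Gorin, Xu and Zhang (2024) and Huang and Zhang (2024) for all $\beta$. See also Bourgade and Huang (2026) for a characterization of bulk and edge limits.

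For $\beta=2$ the cusp is described by the determinantal Pearcey process (Br\'ezin and Hikami 1998, Tracy and Widom 2006, Bleher and Kuijlaars 2007). It is universal over large classes of initial conditions (Capitaine and P\'ech\'e 2016, Neuschel and Venker 2024). Cusp universality at a fixed time was proved for Wigner-type matrices by Erd\H os, Kr\"uger and Schr\"oder (2020) for $\beta=2$, and by Cipolloni, Erd\H os, Kr\"uger and Schr\"oder (2019) for $\beta=1$. For general $\beta$ there is no determinantal formula, and no tridiagonal model is known. To our knowledge, even the existence of a limit was open.

In this paper we construct the limit for every $\beta>0$ and determine exactly which initial conditions lead to it. Take any deterministic initial condition and any $r$ with $\lambda_r(0)<\lambda_{r+1}(0)$. Let $w$ be the unique zero of $\sum_i(\lambda_i(0)-w)^{-3}$ in this gap, and put
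$$\sigma_k=\sum_i(\lambda_i(0)-w)^{-k},\qquad t_*=\frac1{\sigma_2},\qquad \mu=\frac{\sigma_4^{1/4}}{\sigma_2},\qquad \eps=\frac{\max_i(\lambda_i(0)-w)^{-4}}{\sigma_4}.$$
The gap in the free convolution closes at time $t_*$. We rescale around that moment:
\begin{equation}\label{scaled}
x_i(t)=\mu^{-1}\Big(\lambda_{r+i}(t_*+\mu^2t)-w+\sigma_1\,(t_*+\mu^2t)\Big).
\end{equation}
Thus $x_0$ and $x_1$ are the two particles next to the gap. By Brownian scaling, $x$ solves \eqref{DBM} with an added constant drift. We realize it so that $x_i$ is driven by $B_i$, where $(B_i)_{i\in\Z}$ is a fixed family of independent two-sided Brownian motions.

\begin{theorem}\label{main}
For every $\beta>0$ there is a family of continuous ordered paths $(\cP_i(t))_{i\in\Z,\,t\in\R}$, adapted to the increments of $(B_i)$, and there are constants $c,C>0$, such that for every $n$, every initial condition and every gap,
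\begin{equation}\label{rate}
\PP\Big(\sup_{|i|,|t|\le\eps^{-c}}|x_i(t)-\cP_i(t)|>\eps^c\Big)\le C\eps^c .
\end{equation}
Along a sequence of initial conditions, $x$ converges in law to $\cP$ (finitely many paths at a time, locally uniformly in $t$) if and only if $\eps\to0$.
\end{theorem}

We call $\cP$ the {\bf Pearcey-$\beta$ process}. For $\beta=2$ it is the Pearcey process, by the results quoted above. The hypothesis $\eps\to0$ is a Lindeberg condition, and the initial empirical measures need not converge. If all the distances $|\lambda_i(0)-w|$ are of order $\sqrt n$, then $\eps$ is of order $1/n$ and $\mu$ is of order $n^{-1/4}$.

The second theorem describes the limit. Let $\pi\rho_t(u)$ be the largest imaginary part of a root $v$ of $v^3+tv+u=0$. For $t<0$ the density $\rho_t$ vanishes exactly on $|u|\le2(|t|/3)^{3/2}$.

\begin{theorem}\label{props}
(a) For every $\alpha>0$, almost surely and locally uniformly in $t$,
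$$\max\{i:\cP_i(t)\le u\}=\int_0^u\rho_t+O(|u|^\alpha)\qquad\text{as }|u|\to\infty.$$
(b) The process $\cP$ solves, for all $t\in\R$, the infinite system
$$d\cP_i=\sqrt{2/\beta}\,dB_i+\lim_{k\to\infty}\sum_{-k<j\le k,\ j\ne i}\frac{dt}{\cP_i-\cP_j}.$$
(c) As $s\to\infty$, the sequences
$$\Big(\frac{\cP_i(-s)-2(s/3)^{3/2}}{(3s)^{1/6}}\Big)_{i\ge1}\quad\text{and}\quad\Big(\frac{-\cP_{1-i}(-s)-2(s/3)^{3/2}}{(3s)^{1/6}}\Big)_{i\ge1}$$
converge jointly, in finite-dimensional distributions, to two independent copies of $(\Lambda_{i-1})_{i\ge1}$.
\end{theorem}

So long before the collision the two edges have independent $TW_\beta$ fluctuations. For $\beta=2$ this transition was studied by Adler, Cafasso and van Moerbeke (2011) and by Bertola and Cafasso (2012). We do not obtain a random operator or a closed formula for $\cP$.

Several ideas in the proof come from earlier work. Driving two systems by the same noise goes back to Bourgade, Erd\H os, Yau and Yin (2016), and Landon (2020) used it to compare different $n$ at the edge. We prove rigidity by the method of characteristics, as in Huang and Landon (2019). Monotonicity of \eqref{DBM} was used by Tsai (2016) to solve the infinite system in the bulk. Our main estimate is a local $L^1$ contraction in the spirit of Kruzhkov (1970), with a weight that moves along a characteristic, like the observable of Bourgade (2022). We combine it with six almost conserved quantities, which make all estimates independent of $n$.

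Section \ref{s:outline} reduces \eqref{rate} to three propositions, which are proved in Sections \ref{s:gap} to \ref{s:cusp}. Section \ref{s:limit} proves Theorem \ref{props} and the necessity of $\eps\to0$.

\paragraph{Preliminaries and notation.}
Let $(a_i)_{i\in I}$ be nondecreasing, where $I$ is a finite interval of integers containing $1$, with $a_i<0$ for $i\le0$ and $a_i>0$ for $i\ge1$. Put $\tau_0=(\sum a_i^{-2})^{-1}$ and $\theta=\sum a_i^{-1}$. The {\bf system} with these data starts from $x_i(-\tau_0)=a_i$ and follows
$$dx_i=\sqrt{2/\beta}\,dB_i+\Big(\theta+\sum_{j\ne i}\frac1{x_i-x_j}\Big)dt .$$
We set $x_i=-\infty$ for indices below $I$ and $x_i=+\infty$ for indices above $I$. Such particles contribute nothing to sums. The counting function is $N(t,u)=\max\{i:x_i(t)\le u\}$.

Write $f[u,u']=(f(u)-f(u'))/(u-u')$, with $f[u,u]=f'(u)$, and $\kappa=\frac1\beta-\frac12$. For $z$ in the upper half plane $\HH$ let
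$$h_t(z)=\sum_i\frac1{x_i-z}-\theta,\qquad \Psi_t(z)=-\sum_{i\ge1}\log(x_i-z)-\sum_{i\le0}\log(z-x_i)-\theta z .$$
Then $\Psi_t'=h_t$, and $\im\Psi_t(u+i0)=\pi N(t,u)$ away from the particles. It\^o's formula, with the double sums symmetrized, gives
\begin{align}
dh&=(hh'+\kappa h'')\,dt-\sqrt{2/\beta}\,\sum_i(x_i-z)^{-2}dB_i,\label{dh}\\
d\Psi&=\big(\tfrac12h^2-\tfrac12\theta^2+\kappa h'\big)dt-\sqrt{2/\beta}\,\sum_i(x_i-z)^{-1}dB_i.\label{dPsi}
\end{align}
With $\eta=\im z$ we have
\begin{equation}\label{ward}
\sum_i|x_i-z|^{-k}\le\eta^{1-k}\im h(z),\qquad k\ge2 .
\end{equation}

Given a point $\zeta$ with $x_0<\zeta<x_1$, define
$$S_1=h(\zeta),\quad S_k=\sum_i(x_i-\zeta)^{-k}\ \ (k\ge2),\quad \tau=\frac1{S_2},\quad b_i=\frac{x_i-\zeta}\tau,\quad A_k=\sum_ib_i^{-k}\ \ (k\ge 2).$$
Thus $A_k=\tau^kS_k$ and $A_2=\tau$, and
\begin{equation}\label{expand}
h(\zeta+\tau u)=S_1+u+\frac1\tau\Big(A_3u^2+A_4u^3+\sum_i\frac{u^4}{b_i^4(b_i-u)}\Big).
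\end{equation}
The {\it initial values} of these quantities are those at time $-\tau_0$ with $\zeta=0$. In particular $S_1=0$ and $\tau=\tau_0$ initially. For $d\in\{2,3\}$ and $\delta\le\frac12$, a system has {\bf type} $(d,\delta)$ if initially
$$|A_3-1_{d=2}|+|A_4-1_{d=3}|+A_6\le\delta .$$
The inequalities $A_3^2\le A_2A_4$ and $A_4^2\le A_2A_6$ then give $\tau_0\ge1/(4\delta)$. The process \eqref{scaled} is a system with initial values $A_3=0$, $A_4=1$ and $\eps^{3/2}\le A_6\le\eps^{1/2}$. So it has type $(3,\sqrt\eps)$ for small $\eps$. The case $d=2$ describes an edge, and is needed only for Theorem \ref{props}(c).

The deterministic profile is built from the {\bf characteristics}
$$z_t(v)=-tv-v^d .$$
For $z\in\HH$ the equation $z_t(v)=z$ has no real root, so by continuity it has exactly one root $v=m_t(z)$ in $\HH$. Put
$$\Psi_t^*=-\tfrac t2\,m_t^2-\tfrac d{d+1}\,m_t^{d+1},\qquad N^*(t,u)=\tfrac1\pi\im\Psi_t^*(u+i0).$$
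Then $(\Psi^*_t)'=m_t$, and $\frac d{dt}\Psi_t^*(z_t(v))=-v^2/2$. For $d=3$ we have $N^*(t,u)=\int_0^u\rho_t$. For $d=2$ we have $N^*(t,u)=0$ when $u\le t^2/4$. In both cases $N^*(0,u)$ is a positive multiple of $u^{1+1/d}$ for $u>0$. By scaling, $m_t(z)=(1+o(1))m_0(z)$ when $|t|=o(|z|^{1-1/d})$.

\section{Proof of Theorem \ref{main}}\label{s:outline}

Let $K$ be a large parameter. Fix $\nu\ge4000$ and set
$$T=K^{200},\qquad L=K^\nu\ge T^{20},\qquad T_1=L^{200},\qquad\delta=T_1^{-2}.$$
These exponents are far from optimal. Constants $c,C$ depend only on $\beta$ and $\nu$, and all inequalities are claimed for large $K$. A system of type $(d,\delta)$ starts before time $-T_1$. We follow it over three stretches of time, separated by $-T_1$ and $-T$.

\subsection{The distant past}

The first stretch may be arbitrarily long, and most particles may be very far from the profile. We keep track of six numbers only.

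\begin{propo}\label{p:gap}
Suppose that initially $|A_3|\le2$ and $A_4\le2$, and let $2\le s\le\tau_0$. With probability at least $1-Cs^{-1/2}$ there is, at time $-s$, a point $\zeta\in(x_0,x_1)$ such that
$$|S_1|,\quad|\zeta-\tau S_1|,\quad|\tau-s|\ \le\ s^{-1/4},$$
and $A_3,A_4,A_6$ are within $s^{-1/4}$ of their initial values.
\end{propo}

Since $A_6$ stays small, no particle comes close to the middle of the gap. Moreover \eqref{expand} shows that $h$ agrees there with the profile, to high precision.

\subsection{Rigidity}

During the second stretch this agreement is carried along the characteristics to the whole window $[-6L,6L]$. Call a system {\bf rigid} at time $t$ if
\begin{align}
|h_t(z)-m_t(z)|&\le2K/\im z&&\text{for }|z|\le7L\text{ with }\im z\,\im m_t(z)\ge2K,\label{R1}\\
|N(t,u)-N^*(t,u)|&\le C_0K&&\text{for }|u|\le6L,\label{R2}
\end{align}
where $C_0$ is a suitable absolute constant.

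\begin{propo}\label{p:rigid}
With probability at least $1-C/K$, a system of type $(d,\delta)$ is rigid at all times $t\in[-T,K]$.
\end{propo}

\subsection{Forgetting the initial condition}

At time $-T$, the counting functions of two systems differ by $O(K)$ in the window, and they agree in the middle of the gap. During the third stretch the dynamics erases this difference.

\begin{propo}\label{p:contract}
Let $x$ and $y$ be two systems of the same type $(d,\delta)$, driven by the same Brownian motions. Their numbers of particles may differ. With probability at least $1-C/K$,
$$|x_i(t)-y_i(t)|\le1/K\qquad\text{whenever }|t|\le K/2\text{ and }|y_i(t)|\le K^2 .$$
\end{propo}

\subsection{Conclusion}

Take $d=3$ and $\nu=4000$. For $|t|\le K/2$ we have $\pm N^*(t,\pm K^2)\ge cK^{8/3}$. So \eqref{R2} implies $|y_i(t)|\le K^2$ for $|i|\le K$, and Propositions \ref{p:rigid} and \ref{p:contract} give
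\begin{equation}\label{cauchy}
\PP\Big(\sup_{|i|\le K,\ |t|\le K/2}|x_i(t)-y_i(t)|>1/K\Big)\le C/K
\end{equation}
for any two systems of type $(3,\delta)$.

Let $x^{(n)}$ be the process \eqref{scaled} when $n$ particles start at $-1$ and $n$ start at $1$. Here $\eps=1/(2n)$. By \eqref{cauchy}, the sequence $x^{(n)}$ is Cauchy in probability for locally uniform convergence of each path. We define $\cP$ as its limit. It is continuous, ordered and adapted.

For a general initial condition with small $\eps$, choose $K$ so that $\delta=\sqrt\eps$. Apply \eqref{cauchy} with $y=x^{(n)}$ and let $n\to\infty$. This gives \eqref{rate} with $\eps^{-c}=\sqrt K$. For the remaining $\eps$, enlarge $C$. In particular $\eps\to0$ is sufficient for convergence. Its necessity is shown in Section \ref{s:necessity}. \qed

\section{Inside the gap}\label{s:gap}

\begin{proof}[Proof of Proposition \ref{p:gap}]
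We may assume that $s$ is large. Let $\zeta$ solve the random ODE $\dot\zeta=-h_t(\zeta)$ with $\zeta(-\tau_0)=0$. Expanding \eqref{dh} in a Taylor series around $\zeta$ gives, for $k\ge1$,
$$dS_k=\Big(\frac k2\sum_{\substack{p+q=k+2\\p,q\ge2}}S_pS_q+\kappa k(k+1)S_{k+2}\Big)dt-k\sqrt{2/\beta}\sum_i(x_i-\zeta)^{-k-1}dB_i .$$
We stop at time $-s$, or earlier if one of
\begin{equation}\label{six}
S_1,\qquad\zeta-\tau S_1,\qquad\tau+t,\qquad A_3,\qquad A_4,\qquad A_6
\end{equation}
has moved by $s^{-1/4}$. The first three start at $0$. Until we stop, $\tau\ge|t|/2$ and $|A_3|,A_4\le3$. Hence $|b_i|\ge\frac12$ for all $i$. So $\zeta$ is well defined and stays strictly between $x_0$ and $x_1$, and $|A_k|\le C_k$ for every $k\ge3$.

Write $\approx$ for equality up to a differential whose drift and quadratic variation rate are both $O(t^{-2})$. For $p,q\ge3$ with $p+q=k+2$ we have
$$\tau^kS_pS_q=\tau^{-2}A_pA_q,\qquad\tau^kS_{k+2}=\tau^{-2}A_{k+2},\qquad\tau^{2k}S_{2k+2}=\tau^{-2}A_{2k+2}.$$
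Therefore
$$\tau\,dS_1\approx0,\qquad\tau^2dS_2\approx dt,\qquad\tau^kdS_k\approx kA_k\,dt/\tau\quad(3\le k\le6).$$
Now apply It\^o's formula; all its second order terms are $O(|t|^{-3})dt$. We get $d\tau\approx-dt$, and then
$$dA_k\approx\tau^kdS_k+kA_k\,d\tau/\tau\approx0,\qquad d(\zeta-\tau S_1)\approx-S_1(dt+d\tau)-\tau\,dS_1\approx0 .$$
So each quantity in \eqref{six} has total drift and total quadratic variation at most $C/s$. By Doob's inequality, the probability of stopping early is at most $Cs^{-1/2}$.
\end{proof}

We use the proposition at the two times $-T$ and $-T_1$.

\begin{lemma}\label{l:start}
For a system of type $(d,\delta)$, each of the following has probability at least $1-C/K$.

(a) At time $-T$ we have $x_0\le-\frac12T^{25/24}$ and $x_1\ge\frac12T^{25/24}$.

(b) At time $-T_1$, for all $v\in\HH$ with $|v|\le L$, the point $z=z_{-T_1}(v)$ satisfies
$$|z|\,|h(z)-v|\le1,\qquad|\im\Psi(z)-\im\Psi^*(z)|\le1 .$$
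\end{lemma}

\begin{proof}
Let $s=T$ or $s=T_1$. On the event of Proposition \ref{p:gap} we have $A_6\le2s^{-1/4}$, hence $|b_i|\ge2^{-1/6}s^{1/24}$. Also $|\zeta|\le2s^{3/4}$. This gives (a).

For (b) put $e=T_1^{-1/24}=L^{-25/3}$. Take any complex $v$ with $|v|\le L$, and write $z=T_1v-v^d=\zeta+\tau u$. Then
$$\tau(S_1+u)=z-(\zeta-\tau S_1)=\tau v-v^d+O(eL).$$
In particular $u=v+O(e)$, so $A_3u^2+A_4u^3=v^d+O(eL^3)$. The last sum in \eqref{expand} is $O(eL^4)$, because $|b_i|\ge1/(2e)$. Thus
$$h(z)=v+O(eL^4/T_1),$$
which gives the first bound.

The function $\Psi(T_1v-v^d)-\frac12T_1v^2+\frac d{d+1}v^{d+1}$ is analytic for $|v|\le L$. It is real at $v=0$, since $x_0<0<x_1$. Its derivative is $(h(z)-v)(T_1-dv^{d-1})=O(eL^4)$. So its imaginary part is $O(eL^5)$, which gives the second bound.
\end{proof}

\section{Along the characteristics}\label{s:char}

\begin{proof}[Proof of Proposition \ref{p:rigid}]
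We condition on the past at time $-T_1$, on the event of Lemma \ref{l:start}(b).

\medskip\noindent{\bf One characteristic.} Fix $v\in\HH$ with $|v|\le L$. Write $z_t=z_t(v)$ and $\eta_t=\im z_t$, so that $\dot\eta=-\im v$. We consider the times $t\ge-T_1$ for which $\eta_t\im v\ge K$. Over these times,
\begin{equation}\label{ints}
\int\frac K{\eta_t^2}\,dt\le1,\qquad\Theta:=\int\frac{\im v}{\eta_t}\,dt\le C\log K .
\end{equation}
The second bound holds because $K/L\le\eta_t\le2T_1L$.

Let $Y_t=\eta_t\,(h_t(z_t)-v)$, so that $|Y_{-T_1}|\le1$, and stop if $|Y|$ reaches $K$. Until then $\im h_t(z_t)\le\im v+K/\eta_t\le2\im v$. By \eqref{dh},
$$dY=\Big(h'-\frac{\im v}\eta\Big)Y\,dt+\kappa\eta h''\,dt+dM,$$
where $M$ is a martingale. By \eqref{ward},
$$\re\Big(h'-\frac{\im v}\eta\Big)\le\frac{\im h-\im v}\eta\le\frac K{\eta^2},$$
while $|\kappa\eta h''|$ and the quadratic variation rate of $M$ are at most $C\im v/\eta$. For $p\ge1$, the drift of $F=(1+|Y|^2)^p$ is therefore at most
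$$\frac{2pK}{\eta^2}F+C_p\frac{\im v}\eta F^{1-1/(2p)}.$$
We use $F^{1-1/(2p)}\le F/(1+\Theta)+(1+\Theta)^{2p-1}$, Gronwall's lemma and \eqref{ints}. They show that $\EE F\le C_p(\log K)^{2p}$ at the final or stopping time. So $|Y|$ reaches $K$ with probability at most $C_pK^{-p}$.

Next, by \eqref{dPsi}, the process $\im(\Psi_t-\Psi_t^*)(z_t)$ has drift $\im\big(\frac12Y^2/\eta^2+\kappa h'\big)$ and quadratic variation rate at most $C\im v/\eta$. By \eqref{ints}, its total drift is at most $K/2+C\log K$ and its quadratic variation is at most $C\log K$. So, except with probability $C_pK^{-p}$, at all the times considered,
\begin{equation}\label{onechar}
|h_t(z_t)-v|\le K/\eta_t,\qquad|\im(\Psi_t-\Psi_t^*)(z_t)|\le2K .
\end{equation}

\medskip\noindent{\bf All characteristics.} Take $p$ large and apply a union bound over a grid of values $v$ with mesh $L^{-10}$. Let $t\in[-T,K]$ and let $z$ be as in \eqref{R1}. Then $|m_t(z)|\le L/2$, and both $\im z$ and $\im m_t(z)$ are at least $1/L$. The grid point $v$ closest to $m_t(z)$ satisfies $|z_t(v)-z|\le CL^{-8}$ and $\eta_t\im v\ge K$. By \eqref{ward} and Harnack's inequality, $|h|\le CL$ and $|h'|\le CL^2$ between $z$ and $z_t(v)$. So \eqref{onechar} gives \eqref{R1}, together with
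\begin{equation}\label{psi}
|\im(\Psi_t-\Psi_t^*)(z)|\le3K .
\end{equation}

\medskip\noindent{\bf The counting function.} For $y\neq0$ we have $|\arctan(1/y)-y/(1+y^2)|\le C/(1+y^2)$. Summing over the particles, with $y=(x_i-u)/\eta$, gives Pleijel's inequality
$$|\im\Psi(u+i\eta)-\pi N(u)-\eta\re h(u+i\eta)|\le C\eta\im h(u+i\eta).$$
The same holds for $\Psi^*,N^*,m$, by the Nevanlinna representation of $m$. Let $|u|\le6L$. The function $\eta\im m_t(u+i\eta)$ tends to $0$ as $\eta\to0$, and exceeds $L$ at $\eta=L$. Choose $\eta\le L$ where it equals $2K$. Subtracting the two inequalities and using \eqref{R1} and \eqref{psi} gives \eqref{R2}.
\end{proof}

\section{Through the cusp}\label{s:cusp}

In this section we prove Proposition \ref{p:contract}. The two systems may be completely different outside the window. We treat the far particles as an external force, and compare the near ones directly.

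\subsection{The far particles}

Let $k=\lfloor N^*(0,5L)\rfloor$. The set of near indices is
$$J=\{-k<i\le k\}\ \text{ if }d=3,\qquad J=\{-C_0K-1<i\le k\}\ \text{ if }d=2 .$$
For each system define
$$h_J(z)=\sum_{i\in J}\frac1{x_i-z},\qquad G(z)=\theta+\sum_{i\notin J}\frac1{z-x_i},$$
so that $h=h_J-G$. A superscript $x$ or $y$ indicates the system. Let $p_i=x_i\vee y_i$ and $q_i=x_i\wedge y_i$, and set
$$\Delta(u)=\#\{i\in J:q_i\le u<p_i\}.$$

\begin{lemma}\label{l:far}
Suppose that $x$ and $y$ are both rigid at a time $t\in[-T,K]$. Then at that time:

(a) all particles with index outside $J$ lie outside $(-4L,4L)$, and $\Delta\le CK$ on $\R$;

(b) $|G^x|,|G^y|\le CL^{1/d}$ on the disc $|z|\le3L$;

(c) $|G^x-G^y|\le CL^{-1/10}$ on $[-2L,2L]$.
\end{lemma}

\begin{proof}
(a) Since $T\le L^{1/20}$, we have $N^*(t,u)=(1+o(1))N^*(0,u)$ for $4L\le|u|\le6L$. So \eqref{R2} gives the first claim. It also shows that no near particle is to the right of $6L$, and that at most $CK$ of them are to the left of $-6L$. On $[-6L,6L]$ we have $\Delta\le|N^x-N^y|\le2C_0K$.

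(b) By \eqref{R1}, $|h(iL)|\le CL^{1/d}$. Also $|h_J(iL)|\le|J|/L\le CL^{1/d}$. For $|z|\le3L$, part (a) gives
$$|G(z)-G(iL)|\le C\sum_{i\notin J}\frac L{x_i^2+L^2}\le C\im h(iL).$$

(c) On the upper half of the circle $|z|=3L$, Harnack's inequality gives $\im m_t(z)\ge c\eta L^{1/d-1}$, where $\eta=\im z$. So \eqref{R1} applies where $\eta\ge L^{2/5}$, and there $|h^x-h^y|\le4K/\eta$. Moreover
$$|h_J^x-h_J^y|\le\int\frac{\Delta(u)\,du}{|u-z|^2}\le\frac{CK}\eta .$$
Hence $|G^x-G^y|\le CK/|\im z|$ on the circle, except on two arcs of length $CL^{2/5}$, where we use (b). By Cauchy's formula, on $[-2L,2L]$,
\[|G^x-G^y|\le\frac CL\big(K\log L+L^{2/5}L^{1/2}\big)\le CL^{-1/10}.\qedhere\]
\end{proof}

\subsection{A weighted distance}

We use the characteristic with $v=Ke^{3\pi i/(2d)}$, which is $z_t=iK^d-tv$. For $t\in[-T,K/2]$ we have $\eta_t=\im z_t\ge K^d/2$ and $|z_t|\le2TK$. So \eqref{R1} applies at $z_t$, where $m_t(z_t)=v$.

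Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ on $[-L,L]$ and to $0$ outside $[-2L,2L]$, with $|\chi^{(j)}|\le CL^{-j}$ for $j=1,2$. Define
$$\varphi_0(u)=\im\frac1{u-z_t}=\frac{\eta_t}{|u-z_t|^2},\qquad\varphi=\chi\varphi_0,\qquad\Phi(u)=\int_{-\infty}^u\varphi,$$
and the distance
$$W_t=\sum_{i\in J}|\Phi(x_i)-\Phi(y_i)|=\sum_{i\in J}\big(\Phi(p_i)-\Phi(q_i)\big)=\int\Delta\,\varphi .$$

\begin{lemma}\label{l:drift}
For almost every $t\in[-T,K/2]$ at which both systems are rigid, the drift of $W$ is at most
$$CK\eta_t^{-2}\,W_t+CKL^{-1/10}.$$
\end{lemma}

\begin{proof}
{\bf Monotonicity.} The two systems have the same noise, so $x_i-y_i$ is absolutely continuous in time when both are finite. Hence $p_i$ has martingale part $\sqrt{2/\beta}\,B_i$, and for almost every $t$ its drift is that of a system attaining the maximum. The same holds for $q_i$ and the minimum.

Suppose, say, that $p_i=x_i$. For $j\ne i$, the points $x_j\le p_j$ lie on the same side of $p_i$, so $1/(p_i-x_j)\le1/(p_i-p_j)$. Let a bar denote the average over the two systems. By Lemma \ref{l:far}(c), when $|p_i|\le2L$ the drift of $p_i$ is at most
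$$\sum_{j\in J,\ j\ne i}\frac1{p_i-p_j}+\bar G(p_i)+CL^{-1/10}.$$
The reverse inequality holds for $q_i$, with the opposite sign of the error. These inequalities remain true if some particles are at $-\infty$.

We multiply them by $\varphi\ge0$ and apply It\^o's formula. By \eqref{R1}, $\sum_{i\in J}(\varphi(p_i)+\varphi(q_i))\le2\im\bar h(z_t)\le CK$. So the drift of $W$ is at most $\mathcal A(p)-\mathcal A(q)+CKL^{-1/10}$, where
$$\mathcal A(p)=\sum_{i\in J}\big(\partial_t\Phi+\kappa\varphi'+\bar G\varphi\big)(p_i)+\frac12\sum_{i,j\in J}\varphi[p_i,p_j].$$
Let $\bar X=\frac12\sum_{i\in J}(\delta_{x_i}+\delta_{y_i})$, which also equals $\frac12\sum_{i\in J}(\delta_{p_i}+\delta_{q_i})$. Polarizing the double sum gives
$$\mathcal A(p)-\mathcal A(q)=\sum_{i\in J}\big(f(p_i)-f(q_i)\big)=\int\Delta\,f',$$
where
$$f(u)=\partial_t\Phi(u)+\kappa\varphi'(u)+\bar G(u)\varphi(u)+\int\varphi[u,u']\,d\bar X(u').$$

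\medskip\noindent{\bf Cancellation along the characteristic.} Write $z=z_t$. We have
\begin{gather*}
\varphi[u,u']=\chi(u)\,\varphi_0[u,u']+\chi[u,u']\,\varphi_0(u'),\\
\int\varphi_0[u,u']\,d\bar X(u')=-\im\frac{\bar h_J(z)}{u-z},\qquad\bar G(u)\varphi_0(u)=\im\frac{\bar G(z)}{u-z}+\im\bar G[u,z].
\end{gather*}
Recall that $h=h_J-G$, and note that $\partial_t\varphi_0=-\im\big(v/(u-z)^2\big)$. Thus
$$f'(u)=\chi(u)\,\im\frac{\bar h(z)-v}{(u-z)^2}+\kappa\,\chi(u)\,\varphi_0''(u)+R(u),$$
where
$$R=-\chi'\,\im\frac{\bar h(z)}{u-z}+\kappa\big(2\chi'\varphi_0'+\chi''\varphi_0\big)+\big(\chi\,\im\bar G[\,\cdot\,,z]\big)'+\int\partial_u\chi[u,u']\,\varphi_0(u')\,d\bar X(u').$$
We have $|u-z|^{-2}=\varphi_0/\eta_t$ and $|\varphi_0''|\le2\varphi_0/\eta_t^2$. So by \eqref{R1} the first two terms of $f'$ are at most $CK\eta_t^{-2}\varphi$. Their integral against $\Delta$ is at most $CK\eta_t^{-2}W$.

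The first three terms of $R$ are supported in $[-2L,2L]$. They are $O(L^{-3/2})$, by $|\bar h(z)|\le CK$, Lemma \ref{l:far}(b) and Cauchy's estimates. In the last term, $|\partial_u\chi[u,u']|\le C(L+|u|)^{-2}$ and $\int\varphi_0\,d\bar X\le CK$. Since $\Delta\le CK$, we get $\int\Delta|R|\le CKL^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:contract}]
Condition on the past at time $-T$. Assume that both systems are rigid at that time and satisfy Lemma \ref{l:start}(a). Then $\Delta$ vanishes for $|u|<\frac12T^{25/24}$, and $|z_{-T}|\le2TK$ is much smaller than $T^{25/24}$. Therefore
$$W_{-T}\le CK\cdot\frac{TK}{T^{25/24}}\le K^{-6}.$$
Stop at time $K/2$, or when one of the systems first fails to be rigid. With $C$ as in Lemma \ref{l:drift}, let $g_t=\int_{-T}^tCK\eta_s^{-2}ds$, which is bounded by a constant. The stopped process
$$e^{-g_t}W_t+CKL^{-1/10}(K/2-t)$$
is a nonnegative local supermartingale. Its initial value is at most $2K^{-6}$, because $L^{1/10}\ge T^2$. By the maximal inequality, $W$ exceeds $K^{-5}$ before stopping with probability at most $C/K$. By Proposition \ref{p:rigid} and Lemma \ref{l:start}, with probability at least $1-C/K$ both systems stay rigid and $W\le K^{-5}$ on all of $[-T,K/2]$.

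Finally let $|t|\le K/2$ and $|y_i(t)|\le K^2$. Then $i\in J$ by Lemma \ref{l:far}(a), and $\varphi\ge cK^{-3}$ on $[-K^2-1,K^2+1]$. So $W_t\ge cK^{-3}\min(1,|x_i-y_i|)$, which gives $|x_i-y_i|\le CK^{-2}\le1/K$.
\end{proof}

\section{The limit process}\label{s:limit}

In this section $x^{(n)}$ is the sequence from Section \ref{s:outline}, which converges in probability to $\cP$.

\subsection{The density and the infinite equation}

\begin{proof}[Proof of Theorem \ref{props}(a)]
Take $\nu\geq 4000$ with $\nu>1/\alpha$. The bound \eqref{R2} is a family of inequalities for the positions of finitely many particles. So it passes from $x^{(n)}$ to $\cP$, with $C_0K+1$ in place of $C_0K$. By Proposition \ref{p:rigid}, it holds for $\cP$ on $[-T,K]$ with probability at least $1-C/K$. Now apply the Borel-Cantelli lemma along $K=2^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{props}(b)]
By part (a), locally uniformly in time, $\cP_j$ is of order $j^{3/4}$ and $\cP_j+\cP_{1-j}=O(1)$ as $j\to\infty$. So $\frac1{u-\cP_j}+\frac1{u-\cP_{1-j}}=O(j^{-3/2})$, and the tails of the symmetric sum tend to $0$ locally uniformly in $(t,u)$.

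The far force of $x^{(n)}$ is also small. Apply Lemma \ref{l:far} to $x^{(n)}$ and its mirror image $y_i=-x^{(n)}_{1-i}$; that lemma does not require a common noise. Since $J$ is symmetric, $G^y(u)=-G^x(-u)$, so $|G^x(0)|\le CL^{-1/10}$. By Lemma \ref{l:far}(b), $|(G^x)'|\le CL^{-2/3}$ on $[-2L,2L]$. Hence for large $n$, with probability at least $1-C/K$,
\begin{equation}\label{smallG}
|G^x(u)|\le CL^{-1/10}\qquad\text{for }|u|\le\sqrt L,\ |t|\le K .
\end{equation}

Fix a finite interval $H$ of indices, a rational time $s$ and an integer $l$. For $i\in H$, let $g_i$ be the symmetric sum of $1/(\cP_i-\cP_j)$ over $j\notin H$. Let $g_i^{(n)}$ be $\theta$ plus the corresponding finite sum for $x^{(n)}$. Let $\varrho\le s+1$ be the first time after $s$ at which $|g|\ge l$, or at which one of the two gaps of $\cP$ bordering $H$ is at most $1/l$. By \eqref{smallG}, letting $n\to\infty$ and then $K\to\infty$, we get $\int_s^\varrho|g^{(n)}-g|\,dt\to0$ in probability.

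Let $\xi$ solve \eqref{DBM} for the indices in $H$, started from $\cP_H(s)$, with the added drift $g\,1_{t<\varrho}$. It exists by Girsanov's theorem, as this drift is bounded and adapted. The function $-\sum_{i<j}\log(x_j-x_i)$ is convex on ordered configurations. So on $[s,\varrho]$, in the Euclidean norm,
$$|x_H^{(n)}-\xi|\le|x_H^{(n)}(s)-\cP_H(s)|+\int_s^\varrho|g^{(n)}-g|\,dt .$$
Hence $\xi=\cP_H$, and the equation for $\cP_i$, $i\in H$, holds on $[s,\varrho]$.

This is true almost surely for all $(H,s,l)$ at once. By part (a), at any time $t$ each index $i$ belongs to a finite interval $H$ bordered by two positive gaps. By continuity, $t$ is then interior to one of the corresponding intervals $[s,\varrho]$. Compactness finishes the proof.
\end{proof}

\subsection{The two edges}

\begin{proof}[Proof of Theorem \ref{props}(c)]
Fix $s$, and put $u_0=\sqrt{s/3}$ and $\gamma=(3s)^{1/6}$, so that $\gamma^3=3u_0$. We view $x^{(n)}$ from a different point of its initial gap. By \eqref{expand}, at the starting time,
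$$h(\tau_0u)=u+\tau_0^{-1}\big(u^3+o(1)\big)\qquad\text{as }n\to\infty,$$
locally uniformly for complex $u$. So we may differentiate, and at the point $\zeta=\tau_0u_0$ we find
$$\tau=\tau_0-s+o(1),\qquad\zeta-\tau S_1\to2u_0^3,\qquad A_3\to3u_0,\qquad A_4\to1,\qquad A_6\to0 .$$
With these values of $\zeta,\tau,S_1$, set
$$\tilde x_i(t)=\gamma^{-1}\Big(x_i^{(n)}(\tau-\tau_0+\gamma^2t)-\zeta+S_1\,(\tau+\gamma^2t)\Big).$$
This is again a system, driven by shifted and rescaled copies $\tilde B_i$ of the $B_i$. Dividing space by $\gamma$ divides $A_k$ by $\gamma^k$. So for large $s$, and then large $n$, it has type $(2,2\gamma^{-4})$. Also
$$\tilde x_i(0)\longrightarrow\gamma^{-1}\big(\cP_i(-s)-2(s/3)^{3/2}\big)\qquad\text{in probability as }n\to\infty .$$

Let $y$ be the system of $M=\lceil\gamma^{12}\rceil$ particles, indexed by $1,\dots,M$, which all start at $M^{2/3}$ and are driven by $\tilde B_1,\dots,\tilde B_M$. It has $\tau_0=\theta=M^{1/3}$, $A_3=1$, $A_4=M^{-1/3}$ and $A_6=M^{-1}$. So it also has type $(2,2\gamma^{-4})$. By Brownian scaling, $y(0)$ has the law of the left side of \eqref{RRV} with $M$ particles. Therefore $y_i(0)$ is tight, and $(y_i(0))_i\Rightarrow(\Lambda_{i-1})_i$ as $s\to\infty$. By Proposition \ref{p:contract} with $d=2$, the difference $\tilde x_i(0)-y_i(0)$ tends to $0$ in probability as $n\to\infty$ and then $s\to\infty$.

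The same argument applies to the mirror image of $x^{(n)}$. Its comparison system uses only the $B_i$ with $i\le0$, while $y$ uses only those with $i\ge1$. So the two limits are independent.
\end{proof}

\subsection{Necessity of the Lindeberg condition}\label{s:necessity}

Suppose that the processes \eqref{scaled} converge in law to $\cP$, but $\eps\ge\eps_0>0$ along a subsequence. The paths must eventually be defined on every compact time interval, so $\tau_0\to\infty$. Initially $A_4=1$ and $A_6\ge\eps_0^{3/2}$.

Fix a large $s$. By Proposition \ref{p:gap}, with probability at least $1-Cs^{-1/2}$ we have at time $-s$
$$\max_ib_i^{-2}\ge A_6/A_4\ge\eps_0^{3/2}/4,\qquad\tau\le2s,\qquad|\zeta|\le s .$$
On this event $\min(x_1,-x_0)\le C's$, where $C'$ depends only on $\eps_0$. Passing to the limit,
$$\PP\big(\min(\cP_1(-s),-\cP_0(-s))\le C's\big)\ge1-Cs^{-1/2}.$$
By Theorem \ref{props}(c), the left side tends to $0$ as $s\to\infty$. This contradiction completes the proof of Theorem \ref{main}. \qed

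\section*{References}
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Adler, M., Cafasso, M. and van Moerbeke, P. (2011). From the Pearcey to the Airy process. {\it Electron. J. Probab.} 16.

Bertola, M. and Cafasso, M. (2012). The transition between the gap probabilities from the Pearcey to the Airy process: a Riemann-Hilbert approach. {\it Int. Math. Res. Not.}

Biane, P. (1997). On the free convolution with a semi-circular distribution. {\it Indiana Univ. Math. J.} 46.

Bleher, P. and Kuijlaars, A. (2007). Large $n$ limit of Gaussian random matrices with external source, part III: double scaling limit. {\it Comm. Math. Phys.} 270.

Bourgade, P. (2022). Extreme gaps between eigenvalues of Wigner matrices. {\it J. Eur. Math. Soc.} 24.

Bourgade, P., Erd\H os, L., Yau, H.-T. and Yin, J. (2016). Fixed energy universality for generalized Wigner matrices. {\it Comm. Pure Appl. Math.} 69.

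Bourgade, P. and Huang, J. (2026). Loop equations characterize random matrix statistics. arXiv:2607.07617.

Br\'ezin, E. and Hikami, S. (1998). Universal singularity at the closure of a gap in a random matrix theory. {\it Phys. Rev. E} 57.

Capitaine, M. and P\'ech\'e, S. (2016). Fluctuations at the edges of the spectrum of the full rank deformed GUE. {\it Probab. Theory Related Fields} 165.

C\'epa, E. and L\'epingle, D. (1997). Diffusing particles with electrostatic repulsion. {\it Probab. Theory Related Fields} 107.

Cipolloni, G., Erd\H os, L., Kr\"uger, T. and Schr\"oder, D. (2019). Cusp universality for random matrices II: the real symmetric case. {\it Pure Appl. Anal.} 1.

Dumaz, L. and Vir\'ag, B. (2013). The right tail exponent of the Tracy-Widom $\beta$ distribution. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} 49. arXiv:1102.4818.

Dumitriu, I. and Edelman, A. (2002). Matrix models for beta ensembles. {\it J. Math. Phys.} 43.

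Erd\H os, L., Kr\"uger, T. and Schr\"oder, D. (2020). Cusp universality for random matrices I: local law and the complex Hermitian case. {\it Comm. Math. Phys.} 378.

Gorin, V., Xu, J. and Zhang, L. (2024). Airy$_\beta$ line ensemble and its Laplace transform. Preprint.

Huang, J. and Landon, B. (2019). Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. {\it Probab. Theory Related Fields} 175.

Huang, J. and Zhang, L. (2024). A convergence framework for Airy$_\beta$ line ensemble via pole evolution. Preprint.

Kruzhkov, S. N. (1970). First order quasilinear equations in several independent variables. {\it Mat. Sb.} 81.

Landon, B. (2020). Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$. Preprint.

Neuschel, T. and Venker, M. (2024). Boundary asymptotics of non-intersecting Brownian motions: Pearcey, Airy and a transition. {\it Int. Math. Res. Not.}

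Ram\'irez, J., Rider, B. and Vir\'ag, B. (2011). Beta ensembles, stochastic Airy spectrum, and a diffusion. {\it J. Amer. Math. Soc.} 24.

Tracy, C. and Widom, H. (2006). The Pearcey process. {\it Comm. Math. Phys.} 263.

Tsai, L.-C. (2016). Infinite dimensional stochastic differential equations for Dyson's model. {\it Probab. Theory Related Fields} 166.

Valk\'o, B. and Vir\'ag, B. (2009). Continuum limits of random matrices and the Brownian carousel. {\it Invent. Math.} 177.

\end{document}
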